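\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\Ran}{\RR_{\mathrm{an}}}
\newcommand{\alg}{\mathrm{alg}}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
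\theoremstyle{remark}
\newtheorem{Rk}[theorem]{Remark}

\begin{document}

\title{Exponential-algebraic closedness for abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a complex abelian variety with Lie algebra $\fa$, and let $\exp:\fa\to A$ be its universal covering map. We prove that every free and rotund algebraic subvariety of $\fa\times A$ meets the graph of $\exp$ in a Zariski dense set. This settles the exponential-algebraic closedness conjecture for all abelian varieties. The solutions are constructed over a non-archimedean field, one quotient of $A$ at a time. The Peterzil--Starchenko theorem enters through a rescaling argument which finds suitable regions at infinity, and a counting theorem of Habegger excludes the arithmetic coincidences which remain.
\end{abstract}

\maketitle

\section{Introduction}

If $\wp$ is a Weierstrass function and $\alpha$ is an algebraic function, then the equation $\wp(z)=\alpha(z)$ has infinitely many solutions. The reason is a difference of speeds: on a distant period parallelogram $\alpha$ hardly moves on the Riemann sphere, while $\wp$ covers all of it. In a system of such equations the unknowns are usually tied together by algebraic relations. They cannot be sent to infinity independently or at comparable speeds, and sending one to infinity may keep another bounded. Zilber's conjecture on exponential-algebraic closedness, made in~\cite{Zilber} for the usual exponential function, predicts that there are solutions all the same, unless there is a visible obstruction.

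We prove this conjecture for the covering maps of abelian varieties. Let $A$ be a complex abelian variety with Lie algebra $\fa$ and exponential map $\exp:\fa\to A$, and put $TA:=\fa\times A$. An \emph{exponential point} of $TA$ is a point $(z,\exp z)$. An irreducible subvariety $V\subseteq TA$ is \emph{rotund} if for every abelian subvariety $B$ its image in $T(A/B)$ has dimension at least $\dim A/B$. It is \emph{free} if for every $B\neq A$ both of the maps $V\to\operatorname{Lie}(A/B)$ and $V\to A/B$ are nonconstant.

\begin{theorem}\label{main}
Let $A$ be a complex abelian variety and $V\subseteq TA$ a free and rotund subvariety. Then the exponential points of $V$ are Zariski dense in $V$.
\end{theorem}

This is the abelian case of the conjecture as stated in~\cite[Conjecture~1.3]{AKM}; see also~\cite{BK}.

Our starting point is Scanlon's construction~\cite{Scanlon} of algebraic differential equations from covering maps. For $\exp$ the equation is $\partial\log_A(w)=\partial z$, and it is satisfied along every translate of the graph of $\exp$. The transcendence problem raised at the end of~\cite{Scanlon} is answered in this case by Ax's theorem~\cite{Ax}. The converse problem, of which systems do have solutions, is solved in differentially closed fields by Kirby~\cite{Kirby} and by Aslanyan, Eterovi\'c and Kirby~\cite{AEK}. The differential equation cannot tell the graph from its translates, however. What it gives over $\CC$ is that a rotund variety meets an open set of translates. Theorem~\ref{main} says that a free one meets every translate, and in particular the graph of the covering map itself.

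The closest earlier results concern two special shapes of $V$. Aslanyan, Kirby and Mantova~\cite{AKM} treat varieties which dominate $\fa$, following the work of Brownawell and Masser~\cite{BM} on tori. Gallinaro~\cite{Gallinaro} treats the product of a linear subspace of $\fa$ with a subvariety of $A$, using the density of a linear subspace in a real subtorus. For tori there are further cases in~\cite{Gallinaro2,MM}. Our Lemma~\ref{densestep} combines the idea of~\cite{AKM,BM}, which is to look for solutions near infinity, with the density argument of~\cite{Gallinaro}.

The proof solves $w=\exp z$ in larger and larger quotients of $A$. At each stage we have a polydisc of partial solutions, and we treat the slowest of the remaining coordinates on it. This needs a region at infinity in which the speeds are organized by abelian subvarieties. We find one by combining a minimization in the manner of Langton~\cite{Langton} with a rescaling in the manner of Zalcman~\cite{Zalcman}. As in~\cite{Scanlon}, the Peterzil--Starchenko theorem shows that the analytic objects which arise are algebraic. Arithmetic is needed only when a proper subsystem already has as many equations as unknowns. There we use Habegger's approximate version~\cite{Habegger} of the Pila--Wilkie theorem~\cite{PW}.

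Section~\ref{prelim} collects the tools. Section~\ref{infinity} constructs the regions at infinity. Theorem~\ref{main} is proved in Section~\ref{mt} and specialized in Section~\ref{examples}. Section~\ref{cq} discusses the hypotheses and the usual exponential function, which our theorem does not cover.

\section{Preliminaries}\label{prelim}

Throughout, $A$ has dimension $n$ and period lattice $\Lambda$, and $k\subset\CC$ is a countable algebraically closed field over which $A$ is defined. All fields contain $k$.

\subsection{Ax's theorem}

A subspace $M\subseteq\fa^*$ is \emph{rational} if it is the annihilator of the Lie algebra of an abelian subvariety $B$. We then put $A_M:=A/B$, and write $x_M=(z_M,w_M)$ and $V_M$ for the images in $TA_M$ of a point $x=(z,w)$ and of a variety $V$. Images of varieties are always replaced by their Zariski closures. The rational subspaces are countable in number, are closed under sums and intersections, and have rational complements. A complex subspace $L\subseteq\fa$ is \emph{irrational} if no nonzero rational subspace annihilates it.

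If $V$ is rotund, we call $M$ \emph{tight} when $\dim V_M=\dim M$. The function $\dim V_M-\dim M$ is nonnegative and submodular, so sums and intersections of tight subspaces are tight. We call $V$ \emph{perfectly rotund} if it is rotund and its tight subspaces are exactly $0$ and $\fa^*$.

For $m\in\fa^*$ we write $m\,dz$ and $m\,dw$ for the corresponding invariant forms on $\fa$ and $A$, and we put $\theta_m:=m\,dz-m\,dw$.

\begin{theorem}[Ax~\cite{Ax}; see {\cite[Theorem~3.8]{Kirby}}]\label{ax}
Let $F$ be a field with finitely many derivations and with algebraically closed field of constants $C$. Let $x\in TA(F)$ be such that every $\theta_m$ vanishes on these derivations, and such that $x_M$ is nonconstant for every rational $M\neq0$. If $y$ is a finite tuple from $F$ containing $x$, then $\td(y/C)\geq n+\rk(\partial y)$.
\end{theorem}

\begin{lem}\label{forms}
Let $E\subseteq F$ be algebraically closed fields with $\td(F/E)$ finite, and let $x=(z,w)\in TA(F)$ have locus $V$ over $E$. The following hold in $\Omega_{F/E}$.
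\begin{enumerate}
\item If $V$ is rotund, then the forms $\theta_m$ span a space of dimension $n$.
\item Suppose that $V$ is perfectly rotund and $S\neq\fa^*$ is rational. If $df$ lies in the span of the $\theta_m$ with $m\in S$, then $f\in E$.
\item For every subspace $I\subseteq\fa^*$ defined over $E$,
\[\rk(I\,dw)=\min_{M\text{ rational}}\bigl(\td(w_M/E)+\dim I/(I\cap M)\bigr).\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Theta$ be the span of the $\theta_m$. The $E$-derivations killed by $\Theta$ have field of constants $C=\{f:df\in\Theta\}$. Let $M$ be the largest rational subspace with $x_M$ defined over $C$. Theorem~\ref{ax} for a complement of $M$ gives $\td(F/C)\geq n-\dim M+\td(F/E)-\dim\Theta$. Hence
\[\dim\Theta\geq\td(C/E)+n-\dim M\geq\td(x_M/E)+n-\dim M.\]
This proves (1). Applied to $x_S$, it gives $M\subseteq S$ with $\td(x_M/E)\leq\td(C/E)\leq\dim M$. Thus $M$ is tight, so $M=0$ and $C=E$, proving (2).

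In (3) the inequality $\leq$ is clear. For the other, replace $z$ by a point of $I^\perp$ which is generic over $F$. Then $\dim\Theta=n-\dim I+\rk(I\,dw)$ and $\td(x_M/E)=\dim M/(M\cap I)+\td(w_M/E)$, and the same inequality applies.
\end{proof}

\subsection{Codimension functions}

A \emph{block} is a space $N/S$ with $S\subsetneq N$ rational. It is dual to the Lie algebra of $\ker(A_N\to A_S)$, and so has its own rational subspaces. In a direct sum of blocks, a rational subspace means a direct sum of rational subspaces of the blocks. The following definition is modelled on the codimensions of the projections of a subvariety of $A$, with $\cU$ its family of conormal spaces.

\begin{Def}
Let $P$ be a direct sum of blocks. Let $c$ be an integer valued function on its rational subspaces, with $c(0)=0$ and $0\leq c(M')-c(M)\leq\dim M'/M$ for $M\subseteq M'$. We call $c$ a \emph{codimension function} if there is an irreducible closed family $\cU$ of $c(P)$-dimensional subspaces of $P$ such that, for each complex subspace $I\subseteq P$, a general $U\in\cU$ satisfies
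\begin{equation}\label{kernelform}
\dim(U\cap I)=\max_M\bigl(c(M)-\dim M/(M\cap I)\bigr).
\end{equation}
\end{Def}

For a linear map $\psi$ with kernel $I$, equation \eqref{kernelform} reads
\begin{equation}\label{rankform}
\rk\psi|_U=\min_M\bigl(\rk\psi|_M+c(P)-c(M)\bigr).
\end{equation}
Taking $I$ rational shows that $\dim(U\cap M)\geq c(M)$ for every $U\in\cU$, with equality for general $U$. In particular $c$ is supermodular.

A subspace $T\subseteq P^*$ is \emph{$c$-rotund} if its image $T_M$ in $M^*$ has dimension at least $c(M)$ for every rational $M$. By \eqref{kernelform}, this holds exactly when some $U\in\cU$ restricts injectively to $T$. We call such a $U$ a \emph{witness}. Thus $c$-rotundity is a Zariski open condition.

A rational subspace $M$ is \emph{critical} if $c(M')<c(M)$ for all rational $M'\subsetneq M$, and $c(M')-c(M)<\dim M'/M$ for all rational $M'\supsetneq M$. This is the notion of a cyclic flat from matroid theory.

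\begin{lem}\label{codim}
Let $c$ be a codimension function on $P$.
\begin{enumerate}
\item For rational $S\subsetneq N$, the function $M/S\mapsto c(M)-c(S)$ is a codimension function on $N/S$. A direct sum of codimension functions is a codimension function, with direct sums as witnesses.
\item There are finitely many critical subspaces, and it suffices to test $c$-rotundity on them.
\item Suppose that $S$ is critical or $0$, and that $N$ is critical or $P$. If $M/S$ is critical in $N/S$, then $M$ is critical.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Use the spaces $U\cap N$ and their images modulo $S$. If $I\subseteq N$, we may replace $M$ by $M\cap N$ in \eqref{kernelform}, and if $I\supseteq S$, we may replace it by $M+S$. For a direct sum, take $U_2$ very general. Apply \eqref{rankform} to the first summand modulo $\psi(U_2)$, and then to the second summand modulo $\psi(M_1)$ for each rational $M_1$.

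(2) If $M$ is critical and $I=M$, then $M$ is the only maximizer in \eqref{kernelform}. Indeed, supermodularity gives
\[c(M')-\dim M'/(M'\cap M)\leq c(M\cap M')+c(M+M')-c(M)-\dim(M+M')/M,\]
and the right side is less than $c(M)$ unless $M'=M$. Now fix integers $p$ and $q$. The set of $p$-dimensional $I$ with $\dim(U\cap I)\geq q$ for all $U\in\cU$ is Zariski closed. It is the union of the countably many closed sets $\{I:c(M)-\dim M/(M\cap I)\geq q\}$, hence of finitely many of them. A critical $M$ with $\dim M=p$ and $c(M)=q$ lies only in the set which it indexes. This proves finiteness.

Among the maximizers of $c(M)-\dim T_M$, any one which maximizes $2c(M)-\dim M$ is critical. This proves the second assertion.

(3) Let $M'\subseteq M$ with $c(M')=c(M)$. Then $M'+S=M$, and supermodularity gives $c(M'\cap S)=c(S)$. So $M'\supseteq S$, and $M'=M$. The other condition is checked in the same way, with the submodular function $\dim M-c(M)$ and with $N$ in place of $S$.
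\end{proof}

We use the letter $c$ also for the functions induced as in (1).

\subsection{Dense leaves}

\begin{lem}\label{dense}
Let $L\subseteq\fa$ be irrational and let $\TT$ be the closure of $\exp L$ in the Euclidean topology. Let $w:X\to A$ be a morphism from an irreducible complex variety, such that $T_xX\to\fa/L$ is onto for general $x$. Let $a\in A$. Then $w^{-1}(a+\exp L)$ is Zariski dense in $X$, and $w^{-1}(a+\TT)$ contains a point which is generic over any given countable field of definition.
\end{lem}

\begin{proof}
Let $Y$ be the closure of $w(X)$. We first show that $Y\cap(a+\TT)$ is Zariski dense in $Y$. If $Y$ is a point, then $L=\fa$ and this is clear. Otherwise, suppose that this set lies in the divisor $D$ cut on $Y$ by a section $s$ of an ample line bundle on $A$. Choose a metric with positive curvature $\omega$ and $\|s\|\leq1$.

Choose $L'\subseteq L$ complementary to a general tangent space of $Y$. Integration along $L'$ against Haar measure on $\TT$ defines a closed, strongly positive, $\TT$-invariant current $\Sigma$. Write $*$ for convolution, the direct image of a product under addition. The current $[Y]*\Sigma$ is closed of degree zero, so it is a constant $b$, and $b>0$ by the choice of $L'$. Put $u:=(\log\|s\|\,[Y])*\Sigma$. By the Poincar\'e--Lelong formula,
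\[dd^cu=[D]*\Sigma-(\omega\wedge[Y])*\Sigma.\]
So near $a$ we have $u=u_1-u_2$, where $u_1,u_2$ are plurisubharmonic and $u_1$ is a potential of $[D]*\Sigma$.

The \L ojasiewicz inequality gives $\|s(y)\|\leq C\operatorname{dist}(y,a+\TT)^\epsilon$ on $Y$ for some $C,\epsilon>0$. Hence $u(a')\leq b\epsilon\log|a'-a|+O(1)$ near $a$. The same bound holds for $u_1$, because $u_2$ is bounded above. Thus $[D]*\Sigma$ has a positive Lelong number at $a$, and by invariance has the same Lelong number all along $a+\TT$. By Siu's theorem~\cite{Siu}, the points with at least this Lelong number form a proper closed analytic subset of $A$. It is algebraic, whereas $a+\TT$ is Zariski dense. This is a contradiction.

The set $Y\cap(a+\TT)$ is a finite union of connected real analytic manifolds. One of them is Zariski dense in $Y$, and by Baire's theorem it contains a generic point of $Y$, which lifts to a generic point of $X$. At this point the map $(x,u)\mapsto w(x)-\exp u$ on $X\times L$ is open. So the point is a limit of points of $w^{-1}(a+\exp L)$. As the field of definition was arbitrary, these are Zariski dense.
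\end{proof}

\subsection{O-minimality}

Let ${}^*\RR$ be an $\aleph_1$-saturated ultrapower of the reals with their full structure, and let $\rho\in{}^*\RR$ be positive and infinite. An element is \emph{moderate} if its absolute value is at most $\rho^j$ for some $j\in\ZZ$, and \emph{negligible} if this holds for every $j\in\ZZ$. Let $\cR$ be Robinson's field of moderate elements modulo negligible ones, and put $K:=\cR(i)$. We shall choose $\rho$ only at the end of the proof.

The structure $\Ran$ is polynomially bounded. By~\cite{vdDL}, the field $\cR$ is therefore an elementary extension of $\Ran$, and it lifts to an $\Ran$-elementary substructure of ${}^*\RR$. \emph{Definable} means definable in $\cR$ with parameters. As $\exp$ is a local isometry, it induces a surjective homomorphism $\exp:\fa(K)\to A(K)$. Its kernel comes from the moderate elements of ${}^*\Lambda$, and it is definable on each ball of real radius.

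Let $\cO\subset K$ be the ring of finite elements and $\st:\cO\to\CC$ the standard part. For a set $X$, we write $\st X$ for the set of standard parts of its finite points; all points of $A(K)$ count as finite. We write $x\lesssim y$ if $x/y$ is finite and $x\ll y$ if it is infinitesimal. If $x\lesssim y\lesssim x$, we write $x\asymp y$ and say that $x$ and $y$ have the same \emph{order}. Polydiscs have positive real radius.

First-order facts about definable families, such as the Cauchy estimates and the implicit function theorem, hold over $\cR$. In particular, a finite definable holomorphic function on a polydisc has a holomorphic standard part, and $\st$ commutes with differentiation. By o-minimality, a definable set which contains all large reals contains all sufficiently small positive infinite elements. We call this \emph{overspill}.

For definable $X$, the set $\st X$ is definable in $\Ran$ and $\dim\st X\leq\dim X$; see~\cite{vdD}. Applying this to the boundary of $X$, we see that if $\st X$ has interior, then $X$ contains a ball with standard centre and real radius.

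\begin{lem}\label{omin}
\begin{enumerate}
\item Let $f:\cR^q\to\cR$ be definable. Outside a null subset of $\RR^q$, the values of $f$ at real points have only finitely many orders. If $q=1$, the order is constant on each of finitely many intervals covering all but finitely many reals.
\item Let $\Delta$ be an open ball about $0$ in a complex vector space and $Y$ a smooth quasiprojective complex variety. Let $\cX$ be a member over $\cR$ of an $\Ran$-definable family of closed analytic subsets of $\Delta\times Y$ of dimension at most $e$. Then the part of $\st\cX$ in $\Delta\times Y$ is closed analytic of dimension at most $e$, and its fibre over $0$ is algebraic.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By the preparation theorem~\cite{LR}, on each of finitely many cells we have $f(y,t)\asymp a(y)|t-b(y)|^p$, with $a,b$ definable and $p$ rational. For real $t\neq\st b(y)$ we have $|t-b(y)|\asymp\max(1,|b(y)|)$. Now induct on $q$.

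(2) We may treat the parts of pure dimension separately. Since $\st\cX$ is definable, it is by transfer a limit of real members of the family. These have locally bounded volume by o-minimality. By Bishop's theorem~\cite{Bishop}, such a limit is analytic of the same pure dimension, or empty. The fibre over $0$ is then a definable closed analytic subset of $Y$, and every such set is algebraic by the Peterzil--Starchenko theorem~\cite[Corollary~4.5]{PS}.
\end{proof}

Let $\cH_d$ be the ring of definable holomorphic functions on polydiscs about $0$ in $K^d$, two functions being identified if they agree on a smaller polydisc.

\begin{lem}\label{germs}
\begin{enumerate}
\item Let $f\neq0$ be definable and holomorphic on a polydisc. For some $b\in K^\times$, the function $f/b$ is finite on every smaller polydisc and has nonzero standard part. If $f$ is a unit of $\cH_d$, then $f/f(0)$ is finite on a polydisc.
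\item A countable field of quotients of definable holomorphic functions on a fixed polydisc lies in $\cH_d$, once the origin has been moved to a very general complex point.
\item Let $\phi:E\to\cH_d$ be an embedding of a field and $E'/E$ an algebraic extension. Every embedding $E'\to K$ which extends $f\mapsto\phi(f)(0)$ comes from a unique extension of $\phi$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemma~\ref{omin}, the maxima of $|f|$ on concentric polydiscs have the same order once the real radius is close enough to that of the domain. Take $b$ of this order. For a unit, apply this to $f$ and $1/f$. The product of the two standard parts is a nonzero constant, so neither vanishes at $0$.

(2) Avoid the zeros of the countably many standard parts given by (1).

(3) The discriminant of a minimal polynomial is a unit. Its roots are therefore holomorphic and distinct on a polydisc, and a root is determined by its value at $0$.
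\end{proof}

The last tool is the following counting theorem.

\begin{theorem}[Habegger {\cite[Theorem~6]{Habegger}}]\label{count}
Let $Z\subseteq\RR^q$ be closed and definable in $\Ran$, and let $\epsilon>0$. There are $C\geq1$, $\vartheta\in(0,1]$, and a definable family of subsets of $Z$ with the following properties. Each member is open in the nonsingular locus of a real algebraic set of the same dimension. For all $H\geq1$ and $\nu\geq1/\vartheta$, there are at most $CH^\epsilon$ members such that every point of $Z$ at distance less than $C^{-1}H^{-\nu}$ from an integer point of height at most $H$ is within $H^{-\vartheta\nu}$ of one of them.
\end{theorem}

\section{Transverse varieties at infinity}\label{infinity}

In this section $A$ may be zero, and $L\subseteq\fa$ is any complex subspace. We are also given a direct sum $P$ of blocks, which may come from other abelian varieties, each carrying a codimension function. Let $c$ be the sum of these functions, and put $\fn:=P^*$ and $d:=c(P)$. We write points of $A\times\fn$ as $(w,z)$.

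\begin{Def}
Let $X\subseteq A\times\fn$ be closed and irreducible of dimension $d+\dim\fa/L$. Let $X^\circ$ be the Zariski open set of smooth points $x$ at which $T_xX\to\fa/L$ is onto and its kernel has $c$-rotund image in $\fn$. We call $X$ \emph{transverse} if $X^\circ\neq\varnothing$.
\end{Def}

Transversality may be lost when $X$ is replaced by its cone at infinity. We shall show that it can be kept by contracting rational subquotients at different rates.

A \emph{gauge} consists, in each block, of a flag $0=P^0\subsetneq P^1\subsetneq\dots\subsetneq P^s$ ending with the whole block, whose intermediate members are critical, and of \emph{rates} $0<r_1\leq\dots\leq r_s$ in $\cR$. There are finitely many such flags, and we fix a splitting of each. We identify the gauge with the automorphism $g$ of $\fn(K)$ which multiplies $(P^j/P^{j-1})^*$ by $r_j$. The module $g\fn(\cO)$ is defined by the conditions $m(z)\lesssim r_j$ for $m\in P^j$, so it does not depend on the splitting.

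The gauge is \emph{strict} if $r_1\ll\dots\ll r_s$ in each block. Deleting members of the flags turns any gauge into a strict one with the same module, which we call \emph{equivalent}. For strict $g$, we regard $\st(g^{-1}z)$ as a point of $\gr\fn:=\prod(P^j/P^{j-1})^*$, where it too is independent of the splitting. We take the spaces $P^j/P^{j-1}$ as the blocks of $\gr\fn$.

\begin{prop}\label{expand}
Let $X$ be a transverse variety over $K$ and let $r\in\cR$ be positive and infinite. There is a strict gauge $g$, all of whose rates are $\gg r$, such that $\st(g^{-1}X)\subseteq A\times\gr\fn$ has a transverse component.
\end{prop}

\begin{Rk}\label{chow}
The set $\st(g^{-1}X)$ is read off from the standard part of the Chow point of a projective closure of $g^{-1}X$. The rates act on the Chow coordinates through characters. Up to complex scalings of the blocks, the result depends only on which of the rescaled coordinates have the largest order. So there are finitely many possibilities, each described by linear equations and inequalities in the value group. These may be solved in any nonzero divisible subgroup containing the constants.

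Thus if $X$ and $r$ are defined over an algebraically closed $E\subset K$, the rates may be replaced by elements of $E$. If $X$ is defined over $\CC$ and the conclusion holds for it, we call $X$ \emph{expandable}. In that case there are positive integers $a_j$ such that the gauge $\delta(\kappa)$ with rates $\kappa^{a_j}$ gives a transverse component for every infinite $\kappa$, and this component does not depend on $\kappa$.
\end{Rk}

We start with linear spaces. A gauge is \emph{good} for a $d$-dimensional subspace $T\subseteq\fn(K)$ if $\st(g^{-1}T)\subseteq\gr\fn$ is $c$-rotund for an equivalent strict gauge $g$.

\begin{lem}\label{good}
\begin{enumerate}
\item Every $c$-rotund $T$ of dimension $d$ has a good gauge.
\item There is a semialgebraic function $\gamma(T,g)\geq0$ which is infinitesimal exactly when $g$ is not good for $T$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\tau$ generate $\bigwedge^dT$, and put
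\[D(g):=|g^{-1}\tau|\prod r_j^{c(P^j)-c(P^{j-1})},\]
the product running over all rates. Let $U$ be a witness for $T$ and let $\beta$ generate $\bigwedge^dU$. From $\dim(U\cap P^j)\geq c(P^j)$ we get $0\neq\beta(\tau)\lesssim D(g)$. For each choice of flags, the order of $D(g)$ is thus a piecewise linear function on a closed cone which is bounded below. So some strict gauge $g$ minimizes it.

Suppose that $g$ is not good. Then the image of $\st(g^{-1}T)$ in $M^*$ has dimension $q<c(M)$ for some critical $M$. Refine the flags by the summands of $M$, as Lemma~\ref{codim}(3) allows, and multiply the rates on $M$ by a positive infinitesimal $\epsilon$. If $\epsilon$ is large enough, the rates remain ordered, $|g^{-1}\tau|$ grows by at most the order of $\epsilon^{-q}$, and the product is multiplied by $\epsilon^{c(M)}$. This contradicts minimality.

(2) Fix the flags. The point $(g^{-1}T,(r_j/r_{j+1})_j)$ lies in the product of a Grassmannian and a cube, and goodness depends only on its standard part $(T_0,\epsilon)$. Namely, the zeros of $\epsilon$ select the flags of the equivalent strict gauge, the other entries give a diagonal automorphism $g_\epsilon$, and goodness means that $g_\epsilon T_0$ is $c$-rotund for these flags.

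The bad pairs $(T_0,\epsilon)$ form a semialgebraic set by Lemma~\ref{codim}(2). We claim that it is closed. In a convergent sequence of bad pairs, we may assume that the flags and the offending subspace $M$ are constant. The subspaces $g_\epsilon^*M$ then converge to the corresponding transform of $\gr M$, taken with respect to the finer flags of the limit. Ranks cannot go up in the limit, and $c(\gr M)\geq c(M)$ by supermodularity. So the limit is bad. Let $\gamma$ be the distance to the bad set, truncated at $1$.
\end{proof}

\begin{Def}
Let $X$ be transverse over $K$ and let $a\in A(K)$. The \emph{leaf of $a$} is the $d$-dimensional manifold of all $(u,z)\in L(\cO)\times\fn(K)$ with $(a+\exp u,z)\in X^\circ$.

A \emph{cell} on this leaf consists of a gauge $g$ and a definable holomorphic map $(u,z)$ from a $d$-dimensional polydisc to the leaf. We require that $g^{-1}(z-z(0))$ be finite, that its standard part be an immersion at $0$, and that $g$ be good for the image of $dz$ at $0$. The \emph{box} of the cell is $z(0)+g\fn(\cO)$.
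\end{Def}

Every point of a leaf is the centre of a cell: take a good gauge for the tangent space, and multiply it by a sufficiently small element of $\cR$. We shall enlarge cells until their boxes contain a large ball about the origin.

\begin{lem}\label{far}
Let $X$ be transverse over $K$. The leaf of $a$ is nonempty for all $a$ in a nonempty open subset of $A(\CC)$. Given $\sigma\in\cR$ and a regular function $f$ on $X$ which is nonconstant along general leaves, we may require these leaves to contain a point with $|f|\geq\sigma$.
\end{lem}

\begin{proof}
Choose $x\in X^\circ(K)$ and $d$ regular functions whose differentials are independent along the leaf through $x$. In the second case, include $f$ among them and take $|f(x)|\geq\sigma$. Let $Y$ be the component through $x$ of their fibre. The invariant form $\omega$ which generates the top exterior power of $L^\perp$ restricts to a nonzero top form on $w(Y)$.

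The integral of $\omega\wedge\bar\omega$ is constant in a connected family of complex cycles in $A$. So either every member of the family has a component on which $\omega\neq0$, or none does. Hence $\st w(Y)$ has such a component. The definable set of all $w(y)-\exp u$, with $y\in Y\cap X^\circ$, $u\in L(K)$ and $|u|\leq1$, therefore has a standard part with interior. So it contains a ball with standard centre and real radius.
\end{proof}

We attach a complex variety to each cell. Make $g$ strict, and change $a$ so that $u(0)=0$. Let $\bar u:=\st u$ and $\bar z:=\st g^{-1}(z-z(0))$. Let $B$ be the smallest abelian subvariety whose Lie algebra $\fb$ contains the values of $\bar u$. Then $L_1:=L\cap\fb$ is irrational in $\fb$. The \emph{limit} of the cell is the Zariski closure $X_1\subseteq B\times\gr\fn$ of the germ $(\exp\bar u,\bar z)$.

\begin{lem}\label{improve}
The limit $X_1$ is transverse with respect to $L_1$. If it is expandable, then the same leaf carries a cell whose box contains $z(0)+\kappa g\fn(\cO)$ for some infinite $\kappa$.
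\end{lem}

\begin{proof}
Write $L=L_1\oplus L_2$, let $\Delta$ be the open unit ball of $L_2$, and put $e:=d+\dim\fb/L_1$. Consider
\[\cX:=\{(v,b,y)\in\Delta\times B\times\fn:(a+\exp v+b,\ z(0)+gy)\in X^\circ\}.\]
By the definition of $X^\circ$, this is a manifold of dimension $e$. Its closure is analytic, and its frontier is analytic of smaller dimension. By Lemma~\ref{omin}(2), the fibre of $\st\cX$ over $v=0$ is algebraic of dimension at most $e$. It contains the germ, and so contains $X_1$.

Theorem~\ref{ax} gives $\td(\bar u,\exp\bar u,\bar z/\CC)\geq\dim B+d$. Hence $\dim X_1=e$. Applied to a rational $M\subseteq\fb^*$, it shows that the image of $X_1$ in $B_M$ has dimension at least $\dim(M\cap L_1^\perp)$. By Lemma~\ref{forms}(3), the tangent space of $X_1$ maps onto $\fb/L_1$ at general points. At general points of the germ, the kernel has dimension $d$ and so is the tangent space of the germ. Its image is $c$-rotund near the centre. Thus $X_1$ is transverse.

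Now let $X_2$ be a transverse component of $\st(\delta(\kappa)^{-1}X_1)$ for infinite $\kappa$, and put $\cX_\kappa:=\delta(\kappa)^{-1}\cX$. For real $\kappa$, every point of $\{0\}\times\delta(\kappa)^{-1}X_1$ of norm at most $\kappa$ is within $1/\kappa$ of $\cX_\kappa$. By overspill this holds for an infinite $\kappa$, which we take so small that $g\delta(\kappa)$ defines a strict gauge. Then $\{0\}\times X_2$ is an $e$-dimensional component of $\st\cX_\kappa$.

The singular locus of $\st\cX_\kappa$ and the standard part of the frontier of $\cX_\kappa$ meet $\{0\}\times X_2$ in proper algebraic subsets, again by Lemma~\ref{omin}(2). By Lemma~\ref{dense}, there is $p\in X_2^\circ$ outside these subsets whose $B$-coordinate lies in $\exp L_1$. Choose a branch of the logarithm taking this coordinate into $L_1$, and a witness $U$ at $p$. The map
\[\Psi(v,b,y):=(\log b\bmod L_1,\ y|_U)\]
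is a local isomorphism from $\st\cX_\kappa$ to $\CC^e$ at $(0,p)$.

It follows that the part of $\cX_\kappa$ in a suitable standard neighbourhood of $(0,p)$ maps properly to a polydisc about $\Psi(0,p)$. Having pure dimension $e$, it maps onto this polydisc with finite fibres. Choose a definable section over $\{\log b\in L_1\}$. It is holomorphic outside a set of smaller dimension, hence on some $d$-dimensional polydisc. Its standard part parametrizes a leaf of $X_2^\circ$. So it defines a cell on the original leaf, with $u=v+\log b$ and with box $z(0)+g\delta(\kappa)\fn(\cO)$.
\end{proof}

By a \emph{size} we mean a positive definable function of $(z(0),g)$ whose order does not decrease when the box is enlarged.

\begin{lem}\label{grow}
Let $X$ be transverse over $K$. Fix a size and $\sigma>0$ in $\cR$. Suppose that the leaf of $a$ carries a cell of size $\gtrsim\sigma$ for all $a$ in a nonempty open subset of $A(\CC)$, and that every cell of size $\gtrsim\sigma$ has an expandable limit. Then Proposition~\ref{expand} holds for $X$.
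\end{lem}

\begin{proof}
Attach to a cell the number
\[\pi:=1/\max\bigl(1,\ |g^{-1}z(0)|,\ r^2\|g^{-1}\|\bigr).\]
We first show that for almost every $a\in A(\CC)$ in the given open set, the order of $\pi$ attains a maximum among the cells of size $\gtrsim\sigma$ on the leaf of $a$.

For $\nu\geq1$, a \emph{$\nu$-cell} is a gauge $g$ and a holomorphic map $(u,z)$ from $\{|\zeta|<1/\nu\}$ to a leaf, such that $d$ of the coordinates of $g^{-1}(z-z(0))$ are the variables $\zeta$, and
\[|u|<1,\qquad|g^{-1}(z-z(0))|\leq\nu,\qquad\gamma\geq1/\nu\text{ at }0,\qquad\text{size}\geq\sigma/\nu.\]
The image of a $\nu$-cell is a connected component of a member of a definable family. So the supremum $f(a,\nu)$ of $\pi$ over the $\nu$-cells on the leaf of $a$ is definable; it is taken to be $0$ if there are none.

Fix a countable dense subset $L_0$ of $L$. After restriction and a change of variables, every cell of size $\gtrsim\sigma$ on the leaf of $a$ is a $\nu$-cell on the leaf of some $a+\exp u_0$ with $u_0\in L_0$, for all large real $\nu$. Conversely, all such $\nu$-cells give cells of size $\gtrsim\sigma$ on the leaf of $a$. By Lemma~\ref{omin}(1), for almost every real pair $(a,\nu_0)$, the numbers $f(a+\exp u_0,\nu_0+j)$ with $u_0\in L_0$ and $j\in\mathbb N$ have finitely many orders. So the maximum is attained.

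At a maximal cell, $\pi$ is not infinitesimal, since otherwise Lemma~\ref{improve} would increase its order. So, with $g$ strict, all rates are $\gg r$, and $g^{-1}z$ is finite. The standard part of $(a+\exp u,g^{-1}z)$ is then a $d$-dimensional germ in $\st(g^{-1}X)$. It lies over $a+\exp L$, and its tangent spaces have $c$-rotund images.

Stratify each of the finitely many varieties of Remark~\ref{chow} into smooth strata. By Sard's theorem, we may assume that $a$ is a regular value of $(x,u)\mapsto w(x)-\exp u$ on the product of each stratum with $L$. A general point of the germ then lies in a stratum whose tangent space maps onto $\fa/L$, with kernel of dimension at least $d$. This stratum must have dimension $\dim X$, and the kernel is the tangent space of the germ. So we have found a transverse component.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{expand}]
By Lemmata~\ref{far} and~\ref{grow} with constant size, it suffices to show that every complex transverse variety $X$ is expandable.

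Let $G$ be the group generated by the translations of $\fn$ and the scalings of its blocks. It acts on the product of $A$ with the projective completions of the blocks, and on the Chow variety of this product. We fix $\dim\fn$ and induct lexicographically on
\[\bigl(\dim A,\ \dim\fn-\text{number of blocks},\ \deg X,\ \dim G\cdot[X]\bigr).\]

Consider a cell whose limit is not expandable. By induction, $B=A$ and the flags of its strict gauge are trivial. So up to a translation in $A$, the limit is a component of $\st(h^{-1}X)$, where $h\in G(K)$ is the map $y\mapsto z(0)+gy$. Again by induction, this component has the full degree, and it does not lie in the boundary of the orbit $G\cdot[X]$. So it lies in the orbit. Using a local section of the orbit map, we conclude:
\begin{equation}\label{stuck}
\text{the box of the cell is }s\,\fn(\cO)\text{ for some }s\in G_X(K),
\end{equation}
where $G_X$ is the identity component of the stabilizer of $X$.

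After moving the origin of $\fn$, we have $G_X=\fu\rtimes G_0$, where $\fu$ is a space of translations and $G_0$ is a torus of scalings. Let $\fn=\bigoplus\fn_j$ and $\fu=\bigoplus\fu_j$ be the decompositions into weight spaces for $G_0$, with characters $\chi_j$. If some cocharacter of $G_0$ is positive on every $\chi_j$, it gives a gauge which fixes $X$, and we are done.

Otherwise, by Gordan's theorem of the alternative, there is a relation $\prod_{j\in J}\chi_j^{p_j}=1$ with $J\neq\varnothing$ and with positive integers $p_j$. Use the size
\[\prod_{j\in J}\bigl(|z_j(0)\bmod\fu_j|+\|g|_{\fn_j}\|\bigr)^{p_j}.\]
It is finite on the boxes in \eqref{stuck}. Fix an infinite $\sigma$. By Lemma~\ref{grow}, it remains to find cells of size $\gtrsim\sigma$ on an open set of leaves.

Consider the functions $f=\prod_{j\in J}m_j(z_j)^{p_j}$, where $m_j$ is a linear form on $\fn_j/\fu_j$. If one of them is nonconstant along general leaves, then Lemma~\ref{far} provides the cells. So suppose that they are all constant along leaves.

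For $j\in J$, the function $z_j\bmod\fu_j$ does not vanish identically on $X$. Otherwise scaling $\fn_j$ alone would be an element of $G_0$, contrary to the relation. Comparing the functions $f$, we see that on a general complex leaf we may write locally
\[z_j=v_j+f_je_j\quad(j\in J),\qquad\prod_{j\in J}f_j^{p_j}=\text{constant}\neq0.\]
Here $e_j$ is a constant vector and $f_j$ is a scalar function. Since $X$ is invariant under $\fu$, the $v_j\in\fu_j$ may be taken as part of a coordinate system, such that $u$, the $f_j$, and the $z_j$ with $j\notin J$ depend only on the remaining coordinates.

Fix a witness $U$. Replace each $e_j$ by $\epsilon_je_j$, and consider the Jacobian determinant of $z|_U$ at the centre. It has degree at most one in each $\epsilon_j$, and it is nonzero at $(1,\dots,1)$. The coefficient of $\prod\epsilon_j$ vanishes, because the $df_j$ are linearly dependent. So the determinant is nonzero at another point of $\{0,1\}^J$.

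For those $j$ with $\epsilon_j=0$ at this point, substitute $\sigma v_j$ for $v_j$ and give $\fn_j$ the rate $\sigma$. Give all other blocks the rate $1$. The result is a cell of size $\gtrsim\sigma$, as required.
\end{proof}

\section{Main theorem}\label{mt}

We first solve perfectly rotund systems over $K$. Up to Proposition~\ref{perfect}, we work under the following hypotheses.

\begin{itemize}
\item $E_0\subset K$ is a countable algebraically closed field containing $\rho$.
\item $V\subseteq TA$ is perfectly rotund over $E_0$, with generic point $(z,w)$.
\item $z$ is not defined over $E_0$.
\end{itemize}

No $z_M$ with $M\neq0$ is defined over $E_0$, since such an $M$ would be tight. For rational subspaces $S$ and $N$, put
\[E_{S,N}:=E_0(w_S,z_N)^{\alg},\qquad t(S,N):=\td(E_{S,N}/E_0).\]
The function $t$ is submodular on pairs. In the construction below, $S$ records the equations already solved, and $N$ records the coordinates of $z$ already expressed as functions on a polydisc. Our first lemma tells us how to enlarge $N$ as $S$ grows.

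\begin{lem}\label{potential}
There is a codimension function $c$ on $\fa^*$ such that
\begin{equation}\label{ineq}
t(S,N)-\dim S\geq c(N)-c(S)\qquad\text{for all rational }S,N,
\end{equation}
with the following properties. Call $(S,N)$ \emph{sharp} if $S\subseteq N$ and equality holds. There is a sharp pair $(0,N)$ with $N\neq0$. If $(S,N)$ is sharp and $S\subseteq S'\subseteq N$, then $(S',N')$ is sharp for some $N'\supseteq N$.
\end{lem}

\begin{proof}
Define
\[h_0(S):=n-\dim S,\qquad h_{j+1}(S):=\min_N\bigl(t(S,N)-\dim S+h_j(N)\bigr),\]
and put $c_j:=h_j(0)-h_j$.

We claim that each $c_j$ is a codimension function. For this purpose we may embed $E_0$ in $\CC$ over $k$. The bounds on increments are clear, and for $c_0$ we take $\cU=\{\fa^*\}$. Given a general $U$ in the family for $c_j$ and a general point of $V$, put $U':=\{m:m\,dw\in U\,dz\}$. For a fixed $I$, equation \eqref{rankform} and Lemma~\ref{forms}(3) over $\CC(z_N)^{\alg}$ give
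\[\rk(I\,dw+U\,dz)=\min_{M,N}\bigl(t(M,N)+\dim I/(I\cap M)+h_j(N)\bigr)-h_j(\fa^*).\]
Substituting this in $\dim(U'\cap I)=\dim I-\rk(I\,dw+U\,dz)+\rk(U\,dz)$ gives \eqref{kernelform} for $c_{j+1}$. This proves the claim.

We have $h_1\leq h_0$, so the sequence $h_j$ is nonincreasing. To bound it below, we show that every cyclic sequence $(S_i)_{i\in\ZZ/q}$ satisfies
\[\sum t(S_i,S_{i+1})\geq\sum\dim S_i.\]
Consider the map $(m_i)\mapsto(m_{i+1}dz-s\,m_i\,dw)$ from $(\fa^*)^q$ to $q$ copies of the cotangent space at a general point. Its determinant is $\pm\prod_{\omega^q=1}\det(\omega\,dz-s\,dw)$. This is nonzero for general $s$, by Lemma~\ref{forms}(1). Restricting the map to $\bigoplus S_i$ gives the inequality. Since $n\geq t(S,\fa^*)$, it follows that $h_j(\fa^*)\geq0$, and so $h_j\geq0$.

The $h_j$ are bounded and integer valued. To see that they stabilize, note that by \eqref{kernelform} the function $c_j$ is determined by its values at its critical subspaces, but that these may depend on $j$; we therefore pass to the pointwise limit $h$ and check directly that $c:=h(0)-h$ is a codimension function. For large $j$ the numbers $h_j(0)$ and $h_j(\fa^*)$ are constant, so $c_j$ increases to $c$. For given $p$ and $q$, the closed set
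\[Z_j:=\{I:\dim I=p,\ \max_M(c_j(M)-\dim M/(M\cap I))\geq q\}\]
increases with $j$. It is the common zero set of a linear space of forms of bounded degree in the Pl\"ucker coordinates of $I$, namely the forms expressing $\dim(U\cap I)\geq q$ as $U$ runs through the family for $c_j$. An increasing sequence of sets defined in bounded degree is eventually constant. Taking $I$ rational shows that $c_j=c$ for large $j$.

Thus $h=h_j$ for large $j$, and
\[h(S)=\min_N\bigl(t(S,N)-\dim S+h(N)\bigr).\]
This gives \eqref{ineq}, with equality for some $N$ for each $S$. If $N$ attains the minimum for $S$ and $N''$ attains it for $S'\supseteq S$, then by submodularity $N+N''$ attains it for $S'$. This gives the last assertion.

Finally, suppose that $t(0,N)+h(N)>h(0)$ for all $N\neq0$. Then $h_0(0)=n\geq t(0,\fa^*)+h(\fa^*)>h(0)$, and inductively $h_j(0)>h(0)$ for every $j$. This is impossible.
\end{proof}

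\begin{Def}
Let $(S,N)$ be sharp and put $d:=c(N)-c(S)$. A \emph{chart} for $(S,N)$ consists of an $E_0$-embedding $E_{S,N}\to\cH_d$, by which we regard $w_S$ and $z_N$ as functions of $\zeta$, a rational flag $S=P^0\subsetneq\dots\subsetneq P^s=N$, and rates $1=r_0\ll r_1\ll\dots\ll r_s$. We require the following.
\begin{enumerate}
\item $w_S=\exp z_S$.
\item For $0\leq j\leq s$ and $m\in P^j$, the form $m\,dz/r_j$ is finite on a polydisc.
\item The standard parts of these forms at $0$ define a map
\[\ell=(\ell_1,\dots,\ell_s):\CC^d\to\prod_{j\geq1}(P^j/P^{j-1})^*\]
with $c$-rotund image. In particular, $\ell$ is injective.
\end{enumerate}
\end{Def}

By Lemma~\ref{germs}, we may move the origin of a chart to a very general nearby complex point. We may therefore assume that whenever a rational subspace $M/S$ of $P^1/S$ annihilates the image of $\ell_1$, the differential $dz_M/r_1$ is infinitesimal on a whole polydisc. There are two ways to extend a chart, according to whether such a subspace exists.

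\begin{lem}\label{freestep}
Suppose that a nonzero rational subspace $S'/S$ of $P^1/S$ annihilates the image of $\ell_1$. Then $(S',N)$ is sharp and has a chart.
\end{lem}

\begin{proof}
Condition (3) gives $c(S')=c(S)$. By \eqref{ineq}, $t(S',N)\geq t(S,N)+\dim S'/S$. So equality holds, $(S',N)$ is sharp, and $w_{S'}$ is generic over $E_{S,N}$ in the fibre of $A_{S'}\to A_S$ over $w_S$.

By Lemma~\ref{germs}(1), there is $r$ with $1\leq r\ll r_1$ such that $dz_{S'}/r$ is finite on a polydisc. Substitute $\zeta/r$ for $\zeta$, and divide $r_1,\dots,r_s$ by $r$. Now $\exp z_{S'}$ is definable, and $(\exp z_{S'},z_N)$ takes values in the locus of $(w_{S'},z_N)$. We show that it is generic there.

The map $(w_S,z_N)$ is an immersion, passes through a generic point of its locus, and is killed by the $\theta_m$ with $m\in S$. Since $d=t(S,N)-\dim S$, Lemma~\ref{forms}(1) shows that its tangent space is exactly the kernel of these forms. So by Lemma~\ref{forms}(2),
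\begin{equation}\label{noconst}
\text{in a chart with }S\neq\fa^*\text{, only the elements of }E_0\text{ are constant.}
\end{equation}
In particular, no $z_M$ with $0\neq M\subseteq S'$ is constant. Theorem~\ref{ax} gives
\[\td(\exp z_{S'},z_N/K)\geq\dim S'+d=t(S',N),\]
as required.

So we may set $w_{S'}:=\exp z_{S'}$. After moving the origin, Lemma~\ref{germs} gives an embedding of $E_{S',N}$ in $\cH_d$. Replace $P^0$ by $S'$, omitting the first step of the flag if $S'=P^1$. The conditions on a chart are preserved.
\end{proof}

\begin{lem}\label{densestep}
Put $S':=P^1$, let $B:=\ker(A_{S'}\to A_S)$, and let $\fb$ be its Lie algebra. Suppose that the image $L$ of $\ell_1$ is irrational in $\fb$. Then every sharp pair $(S',N')$ with $N'\supseteq N$ has a chart.
\end{lem}

\begin{proof}
Put $E:=E_{S,N}$, and embed $E$ in $K$ by evaluation at $0$. Choose $w^\circ\in A_{S'}(E)$ above $w_S$, and a rational complement $Q$ of $N$ in $N'$, which we identify with $N'/N$. Let $X\subseteq B\times Q^*$ be the locus of $(w_{S'}-w^\circ,z_Q)$ over $E$.

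\emph{The variety $X$ is transverse.} Let $U_1\oplus\dots\oplus U_s$ be a witness for the image of $\ell$. Let $T\subseteq\CC^d$ be the common kernel of $U_2,\dots,U_s$, and put $L':=\ell_1(T)$. Then $U_1$ restricts isomorphically to $T$ and to $L'$. So $I:=L'^\perp$ is a complement of $U_1$, and
\[\dim(I\cap M/S)\leq\dim M/S-c(M)+c(S)\qquad(S\subseteq M\subseteq S').\]
For $N\subseteq M'\subseteq N'$, inequality \eqref{ineq} and the sharpness of $(S,N)$ now give
\[\td(w_M,z_{M'}/E)\geq\dim(I\cap M/S)+c(M')-c(N),\]
with equality for $(M,M')=(S',N')$. By Lemma~\ref{forms}(3), the forms $I\,dw$ and $M'dz$ have joint rank at least $\dim I+c(M')-c(N)$ on $X$. This says that $X$ is transverse with respect to $L'$.

By Proposition~\ref{expand} and Remark~\ref{chow}, there is a strict gauge $g$ on $Q^*$, with rates in $E$ which are $\gg r_s$, such that $\st(g^{-1}X)$ has a transverse component $X_1$. It is defined over the countable residue field $\bar E$ of $E$.

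\emph{An approximate solution.} Let $\beta(\zeta):=\exp z_{S'}(\zeta)-w^\circ(\zeta)\in B(K)$, let $a:=\st\beta(0)$, and let $\TT$ be the closure of $\exp L$. By Lemma~\ref{dense}, there is $\bar p\in X_1$, generic over $\bar E$, whose $B$-coordinate $b$ lies in $a+\TT$.

The difference $z_{S'}(\xi/r_1)-z_{S'}(0)-\ell_1(\xi)$ is infinitesimal for finite $\xi$, and so by overspill on a ball of infinite radius. By transfer, $\st\exp\ell_1(\xi)$ takes every value in $\TT$ on any such ball. Hence there is an infinitesimal $\zeta^*$ with $\st\beta(\zeta^*)=b$. The rest of the proof applies to every such $\zeta^*$.

\emph{Adding variables.} By Lemma~\ref{germs}(1), evaluation at $\zeta^*$ induces the same valuation and residue map on $E$ as evaluation at $0$. So the variety $g^{-1}X$, evaluated at $\zeta^*$, has a point $p$ with standard part $\bar p$. This point is generic over $E$, because $\bar p$ is generic over $\bar E$. Choose affine coordinates $y=(y_1,\dots,y_e)$ on $g^{-1}X$, where $e=\dim X$, which form a local coordinate system on $X_1$ at $\bar p$.

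Introduce variables $\xi\in K^d$ and $\eta\in K^e$. Embed $E(y)$ in $\cH_{d+e}$ by
\[f\mapsto f(\zeta^*+\xi/r_1)\quad(f\in E),\qquad y\mapsto y(p)+\eta.\]
A nonzero polynomial in $E[y]$ does become a unit: after division by its largest coefficient, it is finite and has nonzero standard part at the origin. By Lemma~\ref{germs}(3), the embedding extends to $E_{S',N'}$ so that $(w_{S'}-w^\circ,g^{-1}z_Q)$ takes the value $p$ at the origin. The standard part $(\bar w(\eta),\bar z(\eta))$ of this map is the local parametrization of $X_1$ by $y$. It does not depend on $\xi$.

\emph{The exact solution.} The equation $w_{S'}=\exp z_{S'}$ is now a definable equation with values in $B$. Its standard part is $\bar w(\eta)=b+\exp\ell_1(\xi)$, which holds at the origin. Let $U'$ be a witness for $X_1$ at $\bar p$. We claim that the linear map
\begin{equation}\label{jac}
(\xi,\eta)\mapsto\bigl(\ell_1\xi-d\bar w(\eta),\ (\ell_j\xi|_{U_j})_{j\geq2},\ d\bar z(\eta)|_{U'}\bigr)
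\end{equation}
is bijective. The dimensions agree. On the kernel we have $\xi\in T$, so $d\bar w(\eta)\in L'$. Transversality gives $\eta=0$. Then $\ell_1\xi=0$, and so $\xi=0$.

By the implicit function theorem, the solutions contain a polydisc of dimension $c(N')-c(S')$ whose centre is infinitesimal. Nonzero elements of $E_{S',N'}$ restrict to units on it. Take the flag $P^1\subset\dots\subset P^s$ with rates $r_j/r_1$, followed by the flag and the rates of $g$. By \eqref{jac}, the space $U_2\oplus\dots\oplus U_s\oplus U'$ is a witness for condition (3). So we have a chart.
\end{proof}

\begin{prop}\label{perfect}
Under the hypotheses at the beginning of this section, $V(K)$ contains an exponential point which is generic over $E_0$.
\end{prop}

\begin{proof}
Let $(0,N)$ be sharp with $N\neq0$. By \eqref{ineq}, the locus $W$ of $z_N$ is transverse, with zero abelian factor. Proposition~\ref{expand} and the step of adding variables in Lemma~\ref{densestep} give a chart for $(0,N)$, which we call the \emph{initial chart}.

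While $S\neq N$, one of Lemmata~\ref{freestep} and~\ref{densestep} applies and enlarges $S$. We end with a sharp pair $(S,S)$ with $S\neq0$. Then $S$ is tight, so $S=\fa^*$. The final chart is an embedding of $E_0(z,w)$ in $\cH_0=K$ under which $w=\exp z$.
\end{proof}

To pass to general varieties we need a choice of solutions. Call a subset of $A(K)$ \emph{small} if, for every real $\epsilon>0$, it lies in the image of an internal set with at most $\rho^\epsilon$ elements. By saturation, a countable union of small sets is small.

\begin{lem}\label{avoid}
Let $V$ be free and perfectly rotund over $k$, and let $E_*\subset{}^*\CC$ be a countable field. One can choose $\rho$, larger than the absolute values of all elements of $E_*$, with the following property. For every small $\cE\subset A(K)$, there is an exponential point of $V(K)$, generic over $E_*$, with $w\notin\cE$.
\end{lem}

\begin{proof}
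For any such $\rho$ the field $E_*$ embeds in $K$. Put $E_0:=E_*(\rho)^{\alg}$. Its residue field does not depend on $\rho$. Construct the initial chart with rates $\rho^{a_j}$, with $\bar p$ independent of $\rho$, and with $y(p)$ standard. As $\bar p$ is generic over $k$, there is no need to move the origin before the first step. The map $g^{-1}z_N$ is semialgebraic over $\RR(\rho)$. So on a polydisc it differs from its standard part by $O(\rho^{-\epsilon})$, for a real $\epsilon\in(0,1]$ which does not depend on $\rho$.

\emph{Case 1: either $V$ dominates $\fa$, or the first step does not finish the construction.} We claim that there is a chart with $S\neq\fa^*$ and $r_1\gtrsim\rho^\epsilon$ whose field contains a function $f\in k(w)\smallsetminus k$. If the first step does not finish, take the chart which it produces and use freeness; in Lemma~\ref{freestep} we may take $r=\max(1,r_1\rho^{-\epsilon})$. If the first step finishes and $V$ dominates $\fa$, then $N=\fa^*$ and $w$ is algebraic over $z$, so the initial chart will do.

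By \eqref{noconst} and Lemma~\ref{germs}, after moving the origin there is a finite function $f_1=(f-b)/b'$, with $b,b'\in K$, whose standard part has nonzero differential at $0$. The values of $f_1$ for $|\zeta|\leq\rho^{-\epsilon/4}$ fill a disc of radius $\asymp\rho^{-\epsilon/4}$. Its values on $\cE$ lie in the image of an internal set with at most $\rho^{\epsilon/4}$ elements. Comparing areas, we find an infinitesimal $\zeta^*$ such that $f_1(\zeta^*)$ is at distance at least $\rho^{-2\epsilon/5}$ from all of them.

Substitute $\zeta^*+\rho^{-\epsilon/2}\zeta$ for $\zeta$. The rates remain infinite, so this is again a chart. On it $f$ takes none of its values on $\cE$. Completing the construction from this chart gives the required point.

\emph{Case 2: $V$ does not dominate $\fa$, and the first step finishes.} Then $N=\fa^*$, there is a single rate $r\geq\rho$, and the step is that of Lemma~\ref{densestep}. The space $L$ is irrational, proper, and independent of $\rho$. So the image of $\Lambda$ in $\fa/L$ is not discrete. By Dirichlet's box principle and saturation, there are a real $C$ and $\mu\in{}^*\Lambda$ such that $\eta:=\operatorname{dist}(\mu,L)$ is positive, $1/\eta$ exceeds the absolute values of all elements of $E_*$, and $|\mu|\leq\eta^{-C}$. Take for $\rho$ a sufficiently large real power of $1/\eta$. Then
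\[z(\xi/r)=z(0)+\ell(\xi)+O(\eta^2)\qquad\text{for }|\xi|\leq\eta^{-C-2}.\]

Choose $\zeta^*$ in Lemma~\ref{densestep} with $|r\zeta^*|\leq1/\eta$. For each $j\in{}^*\ZZ$ with $1\leq j\leq\eta^{-1/2}$, choose $\xi_j$ such that $\ell(\xi_j)-j\mu$ is infinitesimal. Then $\zeta^*+\xi_j/r$ may be used in place of $\zeta^*$. It yields a generic exponential point with
\[w=\exp(z(\zeta^*)+v_j),\qquad v_j\text{ infinitesimal},\qquad v_j\equiv-j\mu+O(\eta^2)\pmod L.\]
So $j$ can be recovered from any lift of $w$ by an internal function. An internal set with at most $\eta^{-1/4}$ elements cannot account for every $j$. Hence $w\notin\cE$ for some $j$.
\end{proof}

Now let $V$ be any free and rotund variety of dimension $n$ over $k$. Let $M_1$ be a minimal nonzero tight subspace, and let $M_0$ be maximal among the tight subspaces with $M_0\cap M_1=0$. Every tight subspace which properly contains $M_0$ contains $M_1$.

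\begin{lem}\label{small}
Let $S\subsetneq S'$ be tight, with $S\supseteq M_0+M_1$ and with no tight subspace strictly between them. Suppose that $z_{S'}$ is algebraic over $k(x_S)$ at the generic point of $V$. Fix $w_0\in A_{M_0}(K)$. Consider the exponential points $x\in V_{S'}(K)$ with $w_{M_0}=w_0$ such that $x_S$ is generic in $V_S$ over $k$, but $x$ is not generic in $V_{S'}$. Their coordinates $w_{M_1}$ form a small set.
\end{lem}

\begin{proof}
We may fix the locus $V'\subsetneq V_{S'}$ of $x$ over $k$, and a bound $|z|\leq\rho^j$, as there are countably many choices. Consider the $\Ran$-definable set of pairs $(z,u)$ with $(z,\exp u)\in V'$, where $u$ lies in a fixed ball which maps onto $A_{S'}$. Our point $x$ gives such a pair, and $\lambda:=z-u$ is the image of a nonstandard lattice point of height $O(\rho^j)$.

This pair is isolated in its fibre under $z-u$. Indeed, $z-u$ locally determines $x_S$ by Lemma~\ref{forms}(1), then $z$ by hypothesis, and then $u$. By analytic cell decomposition, the pairs which are isolated in their fibres are covered by finitely many analytic sections $s$, defined on locally closed analytic cells $Z$. Fix the section for which $(z,u)=s(\lambda)$.

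Fix a real $\epsilon>0$. Apply Theorem~\ref{count} to the closure of $Z$, transfer it to ${}^*\RR$, and take all admissible integers $\nu\leq\log\rho$ together. We obtain an internal list, independent of $x$, of at most $\rho^\epsilon$ members of a definable family. Since $\nu$ may be taken infinite, one member $D$ contains a point $\lambda'$ whose image over $\cR$ is $\lambda$. As $Z$ is locally closed and $s$ is continuous, $D$ lies in ${}^*Z$ near $\lambda'$, and $s(\lambda')$ has image $s(\lambda)$. In particular $s(\lambda')$ gives a generic point of $V'$ over $k$.

Regard $z$, $u$, $w$ and $\lambda=z-u$ as internal analytic germs on $D$ at $\lambda'$. Let $M\subseteq S'$ be the largest rational subspace for which $w_M$ is constant. By Theorem~\ref{ax},
\[\td(u,w,\lambda/{}^*\CC)\geq\dim S'/M+\dim D.\]
On the other hand, $\td(\lambda/{}^*\CC)\leq\dim D$, and $x_M$ is defined over ${}^*\CC(\lambda)$. Hence $\dim V'-\dim V'_M\geq\dim S'/M$. Writing $\partial(M):=\dim V'_M-\dim M$, we have
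\[\partial(M)\leq\partial(S')<0.\]

We claim that $M$ is tight for $V$. Since $V'_S=V_S$ is rotund, $M\not\subseteq S$. Every rational subspace between $S$ and $S'$ is tight, by the hypothesis on $z_{S'}$, so $M+S=S'$. Submodularity gives
\[\partial(S')\leq\partial(M\cap S)+\partial(S')\leq\partial(M)+\partial(S)\leq\partial(S').\]
So equality holds throughout. Thus $M\cap S$ is tight, and on $V'$ the points $x_M$ and $x_S$ are algebraically independent over $k(x_{M\cap S})$. Being algebraic over $k(x_S)$, the point $z_M$ is therefore algebraic over $k(x_{M\cap S})$. The same holds on $V$, because $(x_S,z_{S'})$ has the same locus on $V$ and on $V'$. This proves the claim.

It follows that $M+M_0\supseteq M_1$. So a fixed nonzero multiple of $w_{M_1}$ is a homomorphic image of $(w_M,w_0)$. By o-minimality, for each $M$ there is a standard bound on the number of values which $w_M\circ s$ takes on open subsets of a member of the family on which it is constant. For each $M$, the possible $w_{M_1}$ therefore lie in the image of an internal set with $O(\rho^\epsilon)$ elements. There are countably many $M$, and $\epsilon$ was arbitrary, so saturation completes the proof.
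\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $D\subsetneq V$ be Zariski closed, and choose $k$ so that $V$ and $D$ are defined over it. We look for an exponential point of $V\smallsetminus D$, by induction on $n\geq1$.

We may assume that $\dim V=n$. Suppose instead that $\dim V>n$. Let $f_1,\dots,f_q$ generate $k(V)$, let $p_1,\dots,p_q$ be new variables, and put $p_0:=\sum p_if_i$ and $k':=k(p_0,\dots,p_q)^{\alg}$. If a subfield $F\subset k(V)$ has transcendence degree less than $\dim V$, then $p_0$ is transcendental over $F(p_1,\dots,p_q)$; otherwise differentiation in the $p_i$ would show that every $f_i$ is algebraic over $F$. So over $k'$ every subfield $F$ has transcendence degree $\min(\td(F/k),\dim V-1)$. The locus over $k'$ of the generic point of $V$ is therefore free and rotund, has smaller dimension, and is not contained in $D$. Embed $k'$ in $\CC$ over $k$, and repeat.

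Choose $M_0$ and $M_1$ as above. Replacing $V$ by a component of its preimage under an isogeny, we may assume that $A_{M_0+M_1}=A_{M_0}\times A_{M_1}$. Then $V_{M_0+M_1}=V_{M_0}\times V_{M_1}$, by counting dimensions.

By induction and saturation, $V_{M_0}({}^*\CC)$ has an exponential point $x_0$ which is generic over $k$; this is trivial if $M_0=0$. Choose $\rho$ by Lemma~\ref{avoid} for $V_{M_1}$ and $k(x_0)$, and regard $x_0$ as a point over $K$. Take a maximal chain of tight subspaces from $M_0+M_1$ to $\fa^*$. Let $\cE$ be the union of the small sets given by Lemma~\ref{small} for those steps of the chain to which it applies. Lemma~\ref{avoid} extends $x_0$ to a generic exponential point of $V_{M_0+M_1}(K)$ with $w_{M_1}\notin\cE$.

We extend this point along the chain. Let $S\subset S'$ be a step, and let $x_S$ be a generic exponential point. Suppose first that $z_{S'}$ is algebraic over $k(x_S)$. Then in the fibre of $V_{S'}$ over $x_S$, the coordinate $w_{S'}$ ranges over the whole fibre of $A_{S'}\to A_S$. We choose $z_{S'}$ and put $w_{S'}:=\exp z_{S'}$. The resulting point is generic, because $w_{M_1}\notin\cE$.

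Otherwise, take a component of the fibre over $x_S$, and subtract from it an exponential point of $TA_{S'}(K)$ above $x_S$. We obtain a perfectly rotund subvariety of $T\ker(A_{S'}\to A_S)$ on which $z$ is nonconstant. Proposition~\ref{perfect} gives a generic extension.

We arrive at an exponential point $x\in V(K)$ which is generic over $k$. Consider the $\Ran$-definable set
\[Z:=\{z-u:(z,\exp u)\in V\smallsetminus D,\ |u|<R\},\]
where $R$ is a large real number. By Lemma~\ref{forms}(1), the map $z-u$ is a local isomorphism at $x$. So over $\cR$ the set $Z$ contains a ball of positive radius about the image of some $\lambda\in{}^*\Lambda$. Lift $\cR$ to an elementary substructure of ${}^*\RR$. The lifted ball lies in ${}^*Z$, its radius is not negligible, and its centre is at negligible distance from $\lambda$. Hence $\lambda\in{}^*Z$. By transfer, $Z$ meets $\Lambda$. This gives a complex exponential point of $V\smallsetminus D$.
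\end{proof}

\section{Some solvable systems}\label{examples}

\subsection{The logarithmic derivative}

The translates of the graph of $\exp$ are the level sets of $(z,w)\mapsto w-\exp z$. For free varieties, Theorem~\ref{main} shows that the infinitesimal condition supplied by the differential equation already decides the global question.

\begin{cor}
For a free subvariety $V\subseteq TA$, the following are equivalent.
\begin{enumerate}
\item $V$ is rotund.
\item The forms $\theta_m$ have rank $n$ at some smooth point of $V$.
\item The map $w-\exp z$ takes every value in $A$ on every nonempty Zariski open subset of $V$.
\end{enumerate}
\end{cor}

\begin{proof}
The translates of $V$ are free and rotund if $V$ is, so (1) implies (3). Sard's theorem shows that (3) implies (2). Finally, (2) implies (1), because the $\theta_m$ with $m\in M$ are pulled back from $V_M$.
\end{proof}

\subsection{Images of algebraic varieties}

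Taking $V$ to be a product removes the linearity hypothesis from the systems considered in~\cite{Gallinaro}.

\begin{cor}
Let $W\subseteq\fa$ and $Y\subseteq A$ be irreducible algebraic varieties. Suppose that for every rational $M\neq0$ the images $W_M$ and $Y_M$ have positive dimension, and that $\dim W_M+\dim Y_M\geq\dim M$. Then $\exp(W)\cap Y$ is Zariski dense in $Y$, and $W\cap\exp^{-1}(Y)$ is Zariski dense in $W$.
\end{cor}

\subsection{Elliptic functions}

When $A$ is a product of elliptic curves, Theorem~\ref{main} applies to systems of polynomial equations in the $z_i$, $\wp_i(z_i)$ and $\wp_i'(z_i)$. The lattices may coincide and may have complex multiplication. Zariski density ensures that the solutions can be taken away from the poles and from any further algebraic condition. For powers of a simple abelian variety, it gives the $\Gamma$-closedness hypothesis of Bays and Kirby~\cite[Theorem~1.9]{BK}.

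\section{Concluding remarks and questions}\label{cq}

\subsection{Freeness}

Freeness of the projection to $\fa$ is not enough for Zariski density. Let $A=(\CC/\ZZ[i])^2$, and let $V$ be given by $z_2=z_1^2$ and $w_1=0$. This variety is rotund and no $z_M$ with $M\neq0$ is constant on it, yet every exponential point has $w_2=0$. Lemmata~\ref{avoid} and~\ref{small} exclude coincidences of this kind for free varieties. They do so without counting solutions.

\begin{question}
Let $V$ be free and rotund of dimension $n$, and let $V^\circ$ be the locus where the forms $\theta_m$ give a basis of the cotangent space. How does the number of exponential points of $V^\circ$ with $|z|\leq R$ grow with $R$?
\end{question}

\subsection{The usual exponential function}

We used the compactness of $A$ in two ways. It ensures that a cycle cannot disappear under degeneration, and it keeps all the numbers in the construction polynomially bounded. The second use has no evident substitute for tori. For example, Zariski density for the free and rotund variety
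\[z_1=2it,\quad w_1=\frac{1+it}{1-it},\quad z_2=t^2,\quad z_3=w_2,\quad z_4=2\pi i\,w_3\]
would imply that $\exp(\exp(t^2))$ is not an integer for infinitely many solutions of $\tan t=t$. The heights here are far beyond the range of Theorem~\ref{count}. Proposition~\ref{perfect}, on the other hand, uses no counting.

\begin{question}
Can the proof of Proposition~\ref{perfect} be adapted to semiabelian varieties?
\end{question}

\end{document}
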